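\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}\newcommand{\ii}{{\rm i}}
\newcommand{\cN}{\mathcal N}\newcommand{\cK}{\mathcal K}\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}\newcommand{\cT}{\mathcal T}\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\meas}{meas}

\begin{document}
\title[Exponential stability for the resonant NLS]{Exponential stability for the resonant cubic Schr\"odinger equation on $\T^2$ and $\T^3$}
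\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that most small, linearly stable, finite dimensional tori of the cubic Schr\"odinger equation on the square tori $\T^2$ and $\T^3$ are nonlinearly stable in the energy space for exponentially long times. There are no external parameters. The condition is that any two amplitudes differ by a factor larger than $2+\sqrt3$; below this threshold the tori are unstable.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\ii u_t+\Delta u=\kappa|u|^2u,\qquad \kappa=\pm1,
\end{equation}
on the square torus $\T^n=(\R/2\pi\Z)^n$, $n=2,3$. We study the nonlinear stability, in $H^1$, of small solutions concentrated on finitely many Fourier modes. The dynamical results are Theorems \ref{stab}, \ref{kam} and \ref{inst}. The first two rest on Theorem \ref{alg}, an algebraic statement about the resonances of every order among the frequencies of the normal form.

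We first recall where these solutions come from. The linear flow is $2\pi$-periodic, and one step of Birkhoff normal form leaves a quartic Hamiltonian $Z$, which is a sum over the rectangles of $\Z^n$. This Hamiltonian drives the transfer of energy found in \cite{CKSTT}. Nevertheless, for a generic set $S=\{v_1,\dots,v_m\}\subset\Z^n$ of \emph{tangential sites}, it leaves invariant the tori
\[
T_\xi=\Big\{\sum_{j=1}^m\sqrt{\xi_j}\,e^{-\ii x_j}e^{\ii v_j\cdot\varphi}\ :\ x\in\T^m\Big\},\qquad \xi\in(0,\infty)^m .
\]
M. and C. Procesi \cite{PP12} decomposed the quadratic part of $Z$ at $T_\xi$ into finite blocks, indexed by the components of a graph. With Nguyen \cite{PPN} they proved that the characteristic polynomials of these blocks are irreducible and distinct, and that the spectrum is elliptic for $\xi$ in an open cone. From this, \cite{PP15} obtains invariant tori of \eqref{nls} near $\e T_\xi$, some of them linearly stable; see also \cite{GXY} for $n=2$.

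\subsection{Nonlinear stability}
One wants to know for how long a solution that starts near such a torus stays near it. In dimension one, Bambusi \cite{Ba97} proved that most small finite dimensional tori are stable in $H^1$ for exponentially long times; see also \cite{Ba99,Po}.

In higher dimension, results on very long times use a potential to remove the resonances \cite{BaGr,FG,BeGr}, or a non-rectangular torus \cite{BC}, or concern a single Fourier mode \cite{FGL}. For several modes on the square torus, the longest time we know of is due to Maspero and Procesi \cite{MP}. They treat finite gap solutions depending on one variable, and show that perturbations of size $\delta$ in $H^p(\T^2)$, $p>1$, stay of that size for times $\delta^{-2}$. They list the nonlinear stability of the tori of \cite{PP15} as an open question. They also identify the obstacle to longer times: combinations of four or more frequencies can vanish identically. In the opposite direction, finite gap tori can be strongly unstable in $H^s$ for $0<s<1$ \cite{GHHMP}, and infinite cascades for \eqref{nls} have recently been announced \cite{Ch}.

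\subsubsection{Stability for the NLS}
Write $U=\sum U_ke^{\ii k\cdot\varphi}$ and $\|U\|^2=\sum(1+|k|^2)|U_k|^2$. We measure closeness to $T_\xi$ by
\[
d_\xi(U)=\sum_{j=1}^m\big||U_{v_j}|^2-\xi_j\big|+\sum_{k\notin S}(1+|k|^2)|U_k|^2 .
\]
We assume that $m\ge2$ and that $S$ is \emph{admissible} (Definition \ref{adm}). For each $m$ the admissible sets have density one (Proposition \ref{dens}). Set
\[
\Delta_{ij}=\xi_i^2-14\xi_i\xi_j+\xi_j^2,\qquad
\cE=\{\xi\in(0,\infty)^m:\ \Delta_{ij}>0\ \text{ for all } i\ne j\}.
\]
Thus $\xi\in\cE$ means that any two of the amplitudes $\sqrt{\xi_j}$ differ by a factor larger than $2+\sqrt3$.

\begin{theorem}[Stability Theorem]\label{stab}
Let $n\in\{2,3\}$, let $S$ be admissible and let $\cK\subset\cE$ be compact. There are $a,C,\delta_0>0$ and sets $\cK_\delta\subset\cK$, increasing as $\delta$ decreases, with $\meas(\cK\setminus\cK_\delta)\le C\delta^a$ and the following property. If $0<\delta<\delta_0$, $\xi\in\cK_\delta$, $0<\e\le\delta^{3/2}$ and $d_\xi(u(0)/\e)\le\delta^2$, then the solution of \eqref{nls} exists and satisfies
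\[
d_\xi(u(t)/\e)\le C\delta^2\qquad\text{for}\quad |t|\le\e^{-2}\exp(\delta^{-a}).
\]
\end{theorem}

With $\delta=\e^\theta$, $0<\theta\le2/3$, the time is at least $\exp(\e^{-a\theta})$. The lower bound on $\delta$ reflects the fact that $\e T_\xi$ is only approximately invariant. Near an exactly invariant torus the perturbation may be arbitrarily small.

\begin{theorem}\label{kam}
Fix $\rho_0\in(0,1]$ and let $\delta,\xi,\e$ be as in Theorem \ref{stab}, with $C,\delta_0$ now depending also on $\rho_0$. Let
\[
\cT=\Big\{\sum_j\sqrt{\xi_j+f_j(x)}\,e^{-\ii x_j}e^{\ii v_j\cdot\varphi}+\sum_{k\notin S}g_k(x)e^{\ii k\cdot\varphi}\ :\ x\in\T^m\Big\},
\]
where $f$ is real, and $f,g$ extend holomorphically to $|\mathrm{Im}\,x|<\rho_0$ with $|f|\le\delta^3$ and $\|g\|\le\delta^2$. Assume that $\e\cT$ is isotropic, and invariant under \eqref{nls} and under constant phases. If $d=\dist_{H^1}(u(0)/\e,\cT)\le\delta^2$, then
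\[
\dist_{H^1}(u(t)/\e,\cT)\le C\sqrt d\qquad\text{for}\quad |t|\le\e^{-2}\exp(\delta^{-a}).
\]
\end{theorem}

KAM schemes such as that of \cite{PP15} produce tori of this form, with $\delta$ a positive power of $\e$. Finally, the region $\cE$ cannot be enlarged.

\begin{theorem}\label{inst}
Let $S$ be admissible and suppose that $\Delta_{ij}(\xi)<0$ for some $i\neq j$. There are $c,C>0$ such that, for all small $\delta$ and all $0<\e\le\delta^{3/2}$, some solution has $d_\xi(u(0)/\e)\le\delta^2$ and $d_\xi(u(t)/\e)\ge c$ at a time $0<t\le C\e^{-2}\log(1/\delta)$.
\end{theorem}

\subsubsection{The strategy}
There are two difficulties. The first is the one noted in \cite{MP}. Identically vanishing combinations of frequencies do exist, and we keep the corresponding terms in the normal form. We show instead that none of them changes the number of quanta in the normal modes. The frequencies are algebraic functions of $\xi$, so a relation among them survives any $\Q$-linear functional. We use two kinds of functional. One is the trace, which we can compute thanks to the irreducibility theorem of \cite{PPN}. The other is the imaginary part after specializing to a point where exactly one $\Delta_{ij}$ is negative. Together with mass and energy, the resulting integrals control the $H^1$ distance from the torus. This is the content of Part 1.

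The second difficulty is that $H^1$ is not an algebra, so the nonlinearity is an unbounded vector field. We work instead with the time $2\pi$ map, which is analytic on $H^1$ by Bourgain's estimates and is close to the identity. We embed it in a Hamiltonian flow with bounded vector field, in the spirit of \cite{BeGi,KP}. Since the normal form has only finitely many distinct frequencies, averaging over a finite dimensional torus leaves an exponentially small remainder, as in \cite{BaGi}. This is Part 2. Dispersive estimates were combined with normal forms, in a different way, in \cite{BGR}.

\begin{remark}
The discriminants $\Delta_{ij}$ are those of the $2\times2$ blocks in \cite{PP12}, and arithmetic conditions on $S$ already occur in \cite{GXY,PP12}.
\end{remark}

\begin{remark}
The restriction $n\le3$ is used in Proposition \ref{dens} and Lemma \ref{period}. We claim nothing about infinite times, higher Sobolev norms, or equations without a cubic term. The exponent $a$ is not optimized.
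\end{remark}

\section{Preliminaries}
{\em We describe the graph attached to $S$, state the two results that we take from \cite{PPN}, and write the normal form.}

\subsection{The geometric graph}
Let $S^c=\Z^n\setminus S$. For $w\in\Z^m$, with basis $e_j$, put $\eta(w)=\sum w_j$, $\pi(w)=\sum w_jv_j$ and $|w|=\sum|w_j|$. For $i\ne j$ consider the hyperplanes and spheres
\[
H_{ij}=\{k:(k-v_i)\cdot(v_j-v_i)=0\},\qquad S_{ij}=S_{ji}=\{k:(k-v_i)\cdot(k-v_j)=0\}.
\]
The graph $\Gamma_S$ has vertex set $S^c$. A \emph{black edge} joins $k\in H_{ij}$ to $k+v_j-v_i$, and a \emph{red edge} joins $k\in S_{ij}$ to $v_i+v_j-k$.

\begin{definition}\label{adm}
The set $S$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] No three points of $S$ form a right angle. Each $v_i-v_j$, $i\ne j$, has at least two non-zero coordinates. Moreover $\pi(\ell)\ne0$ whenever $\eta(\ell)=0$ and $0<|\ell|\le2n+2$.
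\item[(A2)] The vertices of each component of $\Gamma_S$ are affinely independent.
\item[(A3)] A point of $S^c$ on one of the spheres lies on no other sphere and on none of the hyperplanes.
\end{itemize}
\end{definition}

For instance, any two sites whose difference is not parallel to an axis form an admissible set. By (A1) the mirror image of a point of $S^c$ is again in $S^c$. Also each sphere carries a red edge: take $v_i$, and replace a coordinate in which it differs from $v_j$ by that of $v_j$. By (A3) a component is either a single red edge or has only black edges (possibly none). We call its vertices \emph{red} or \emph{black} accordingly.

We attach to each $k\in S^c$ a label $w(k)\in\Z^m$. The two ends of a red edge on $S_{ij}$ get the labels $e_i$ and $e_j$. In a black component we choose a root $k_0$ with label $0$, and add $e_j-e_i$ along each edge from $k\in H_{ij}$ to $k+v_j-v_i$. This is consistent by (A1), since a simple cycle has at most $n+1$ edges. We have
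\[
\eta(w(k))=0,\qquad k=k_0+\pi(w(k)),\qquad |k|^2=|k_0|^2+\sum_jw_j(k)|v_j|^2 .
\]
It follows that the labels of a black component form an affinely independent set $A$, its \emph{shape}, and that two sites are adjacent exactly when their labels differ by some $e_j-e_i$. There are finitely many shapes. Let $M_A(\xi)$ be the symmetric matrix indexed by $A$, with diagonal entries $w\cdot\xi$, with entry $2\sqrt{\xi_i\xi_j}$ at $(w,w')$ when $w'-w=e_j-e_i$, and zero elsewhere.

We use the following results of \cite{PPN}. The first is stated in \S2.1 there. The second is the irreducibility theorem of its Part 2, applied to the graph $-A$, which has no red edges.
\begin{itemize}
\item[(P1)] Condition (A2) holds for all $S\in\Z^{nm}$ outside the zero set of a non-zero polynomial.
\item[(P2)] Let $A\subset\ker\eta$ be affinely independent and connected by the steps $e_j-e_i$. Then $\chi_A(t,X)=\det(t-M_A(X))$ is an irreducible element of $\Z[t,X_1,\dots,X_m]$.
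\end{itemize}

\subsection{Some background}
With $u=\e U$ and $\lambda=\e^2$, equation \eqref{nls} becomes
\begin{equation}\label{resc}
\ii U_t+\Delta U=\kappa\lambda|U|^2U .
\end{equation}
It conserves the mass $\mathbb L=\sum|U_k|^2$ and the energy $E_\lambda=\mathbb K+\frac{\kappa\lambda}2\int|U|^4$, where $\mathbb K=\sum|k|^2|U_k|^2$ and the measure is normalized. A Hamiltonian $f$ has the vector field $X_f$ given by $\ii\dot U_k=\partial f/\partial\bar U_k$, and $\{f,g\}=df\cdot X_g$. We denote the symplectic form by $\varpi$. Holomorphy always refers to the complexification in which $U$ and $\bar U$ are independent.

The resonant part of $\frac12\int|U|^4$ is $\mathbb L^2+Z$, where
\[
Z=-\frac12\sum_k|U_k|^4+2\sum\big(U_{k_1}U_{k_3}\bar U_{k_2}\bar U_{k_4}+\text{c.c.}\big).
\]
The last sum runs over the non-degenerate rectangles of $\Z^n$, with diagonals $\{k_1,k_3\}$ and $\{k_2,k_4\}$. We shall see in Lemma \ref{period} that $X_Z$ is a continuous cubic map of $H^1$.

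\subsection{The normal form}\label{snf}
Near $T_\xi$ we use the coordinates $(x,y,z)$ defined by
\begin{equation}\label{chart}
U_{v_j}=\Big(\xi_j+y_j-\sum_{k\in S^c}w_j(k)|z_k|^2\Big)^{1/2}e^{-\ii x_j},\qquad U_k=e^{-\ii w(k)\cdot x}z_k\quad(k\in S^c).
\end{equation}
They are action-angle variables on $S$, followed by the rotation introduced in \cite{PP12}. They are symplectic, with $\dot x=\partial_yf$, $\dot y=-\partial_xf$ and $\ii\dot z=\partial_{\bar z}f$. On a complex neighborhood $|\mathrm{Im}\,x|<2$, $|y|+\|z\|<c$, the chart is holomorphic, and its differential and inverse differential are bounded. These bounds are uniform for $\xi$ in compact sets.

Give weight $2$ to $y$ and weight $1$ to $z,\bar z$. By (A1) no rectangle has three vertices in $S$. The rectangles with two vertices in $S$ correspond to the edges $\{k,k'\}$ of $\Gamma_S$. Hence $Z$ is the sum of a constant, of terms of weight at least $3$, and of
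\begin{multline*}
\cN=-\xi\cdot y+\sum_{k\in S^c}(w(k)\cdot\xi)|z_k|^2\\
+2\sum_{\rm black}\sqrt{\xi_i\xi_j}\,(z_k\bar z_{k'}+\text{c.c.})+2\sum_{\rm red}\sqrt{\xi_i\xi_j}\,(z_kz_{k'}+\text{c.c.}).
\end{multline*}
Up to additive constants, $\mathbb L$ and $\mathbb K$ become
\[
L_2=\sum_jy_j+\sum_{k\ \rm black}|z_k|^2,\qquad
K_2=\sum_j|v_j|^2y_j+\sum_{k\in S^c}\Big(|k|^2-\sum_jw_j(k)|v_j|^2\Big)|z_k|^2 .
\]

Now let $\xi\in\cK\subset\cE$. On a black component of shape $A$ the matrix of $\cN$ is $M_A(\xi)$, and we diagonalize it by an orthogonal map. On a red edge with $w(k)=e_i$, $w(k')=e_j$ we put
\[
z_k=\zeta_k\cosh\phi-\bar\zeta_{k'}\sinh\phi,\quad z_{k'}=\zeta_{k'}\cosh\phi-\bar\zeta_k\sinh\phi,\quad \tanh2\phi=\frac{4\sqrt{\xi_i\xi_j}}{\xi_i+\xi_j}.
\]
This is possible because $\Delta_{ij}>0$. It turns the block into $\mu_{(i,j)}|\zeta_k|^2+\mu_{(j,i)}|\zeta_{k'}|^2$, where
\[
\mu_{(i,j)}=\tfrac12\big(\sqrt{\Delta_{ij}}+\xi_i-\xi_j\big).
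\]
The components have bounded diameter. So the symplectic map $z\mapsto\zeta$ and its inverse are bounded, both in $\ell^2$ and for $\|\cdot\|$, uniformly on $\cK$. It preserves $\sum_{\rm black}|z_k|^2$. Near $T_\xi$ the function $d_\xi$ is comparable with $|y|+\|\zeta\|^2$.

Each variable $\zeta_k$ has a \emph{type} $\alpha(k)$, taken from a finite list. A black type is a shape $A$ together with an eigenvalue $\mu_\alpha$ of $M_A(\xi)$. A red type is an ordered pair $(i,j)$. Setting $J_\alpha=\sum_{\alpha(k)=\alpha}|\zeta_k|^2$, we get
\[
\cN=\omega\cdot J,\qquad \omega=(-\xi,(\mu_\alpha)_\alpha)\in\R^D,\qquad J=(y,(J_\alpha)_\alpha).
\]
We call $\nu\in\Z^D$ \emph{resonant} if $\nu\cdot\omega=0$.

\part{Sites and resonances}

\section{Admissible sites}

\begin{proposition}\label{dens}
Let $n\in\{2,3\}$. Among the $m$-tuples of lattice points in $[-N,N]^n$, only $O(N^{nm-1/4})$ are not admissible.
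\end{proposition}

\begin{proof}
By (P1), conditions (A1) and (A2) fail only on a hypersurface, hence for $O(N^{nm-1})$ tuples. Suppose that (A1) holds and that (A3) fails at $k\in S_{ij}$. The hyperplanes $H_{ij},H_{ji}$ meet $S_{ij}$ only in $v_i,v_j$. So $k$ lies on $H_{lp}$, $H_{pl}$ or $S_{lp}$ for some $l\notin\{i,j\}$ and $p\ne l$. We fix all sites except $v_l$ and count the possible $v_l$.

By the classical bounds for sums of two and three squares, a sphere having two lattice points of size $O(N)$ as a diameter contains at most $N^{n-2+o(1)}$ lattice points. This bounds the number of choices for $k$. If $k\in H_{lp}$, then $v_l$ lies on the sphere with diameter $[k,v_p]$. This case gives at most $N^{2n-4+o(1)}\le N^{n-1+o(1)}$ choices.

In the other two cases $v_l$ lies on a hyperplane, determined by $k$, with normal $k-v_p\neq0$. Let $q_k$ be the primitive vector in that direction. On the hyperplane, $n-1$ coordinates determine the last one, and they satisfy a primitive linear congruence modulo the largest entry of $q_k$. Since $|q_k|=O(N)$, this leaves $O(N^{n-1}/|q_k|)$ choices. For $n=2$ the sum over $k$ is at most $N^{1+o(1)}$. For $n=3$, a line through $v_p$ meets $S_{ij}$ at most twice. Splitting the sum at $|q_k|=N^{1/3}$ gives
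\[
\sum_k|q_k|^{-1}\le CN^{2/3}+N^{1+o(1)}N^{-1/3}.
\]
In all cases there are at most $N^{n-1/3+o(1)}$ choices for $v_l$.
\end{proof}

\section{Relations among the frequencies}

\subsection{The resonances}
For a black type $\alpha$ of shape $A$, let $\bar w_\alpha\in\Q^m$ be the barycenter of $A$. For a red type let $\bar w_{(i,j)}=(e_i-e_j)/2$. In both cases $\eta(\bar w_\alpha)=0$.

\begin{theorem}[Resonance Theorem]\label{alg}
Let $\xi\in\cE$ have algebraically independent coordinates over $\Q$. If $\sum_\alpha\nu_\alpha\mu_\alpha=\ell\cdot\xi$ with $\nu_\alpha\in\Z$ and $\ell\in\Z^m$, then
\[
\ell=\sum_\alpha\nu_\alpha\bar w_\alpha\qquad\text{and}\qquad\sum_{\alpha\ \rm red}\nu_\alpha=0 .
\]
\end{theorem}

\begin{proof}
Let $\mathbb F=\Q(\xi)$, a field of rational functions, and let $\overline{\mathbb F}$ be its algebraic closure in $\C$. The normalized trace $\mathrm{tr}:\overline{\mathbb F}\to\mathbb F$ sends an element to the mean of its conjugates, and it is $\mathbb F$-linear.

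By (P2) and Gauss' lemma, the conjugates of a black $\mu_\alpha$ are all the eigenvalues of $M_A(\xi)$. So $\mathrm{tr}\,\mu_\alpha=\bar w_\alpha\cdot\xi$. The same formula holds for red types, because $\Delta_{ij}$ is not a square in $\mathbb F$. Applying $\mathrm{tr}$ to the relation gives the first claim.

Now fix a pair $\{i,j\}$. Choose $\xi'\in(0,\infty)^m$, with algebraically independent coordinates, such that $\Delta_{ij}(\xi')<0$ and $\Delta_{lp}(\xi')>0$ for all other pairs. For example, take $\xi'_i$ and $\xi'_j$ close to $1$, and the other coordinates close to distinct positive powers of $100$. The map $\xi\mapsto\xi'$ extends to a field embedding $\iota:\overline{\mathbb F}\to\C$.

The image of a black $\mu_\alpha$ is an eigenvalue of the real symmetric matrix $M_A(\xi')$, so it is real. The images of the $\xi_l$, and of $\sqrt{\Delta_{lp}}$ for the other pairs, are real too. The image of $\sqrt{\Delta_{ij}}$ is not. Applying $\mathrm{Im}\circ\iota$ to the relation gives $\nu_{(i,j)}+\nu_{(j,i)}=0$. We conclude by summing over the pairs.
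\end{proof}

\begin{corollary}\label{ints}
For $\xi$ as in Theorem \ref{alg}, each of the functions
\[
I_0=\sum_{\alpha\ \rm red}J_\alpha,\qquad I_j=y_j-\sum_\alpha\bar w_{\alpha,j}J_\alpha\quad(1\le j\le m)
\]
has the form $\beta\cdot J$, with $\beta$ independent of $\xi$ and orthogonal to all resonant $\nu$. Moreover, uniformly for $\xi\in\cK$,
\begin{equation}\label{coer}
C^{-1}(|y|+\|\zeta\|^2)\le |L_2|+|K_2|+\sum_{j=0}^m|I_j|\le C(|y|+\|\zeta\|^2).
\end{equation}
\end{corollary}

\begin{proof}
The first statement rephrases Theorem \ref{alg}, and the upper bound is clear. Since $\eta(\bar w_\alpha)=0$ we have $\sum_{j\ge1}I_j=\sum_jy_j$. Therefore
\[
\sum_k|\zeta_k|^2=I_0+L_2-\sum_{j\ge1}I_j .
\]
This controls the $\ell^2$ norms of $\zeta$ and $z$. Then $I_j$ controls $y_j$, and finally $K_2$ controls $\sum|k|^2|z_k|^2$.
\end{proof}

\subsection{Small divisors}

\begin{lemma}\label{dio}
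There are $b,c,a_1,C>0$ and sets $\cK_\delta\subset\cK$, increasing as $\delta$ decreases, with $\meas(\cK\setminus\cK_\delta)\le C\delta^{a_1}$ and the following property. Each $\xi\in\cK_\delta$ has algebraically independent coordinates, and
\[
|\nu\cdot\omega|\ge c\,\delta^{1/2}|\nu|^{-b}\qquad\text{for every non-resonant }\nu\in\Z^D .
\]
\end{lemma}

\begin{proof}
Each entry of $\omega$ is a root, at $X=\xi$, of a homogeneous polynomial of $\Z[t,X]$ that is monic in $t$. For the red types it is $t^2-(X_i-X_j)t+3X_iX_j$. Let $\mathsf d$ be the product of the degrees of these $D$ polynomials. For $\nu\ne0$ form $\prod(t-\nu\cdot\omega')$, where $\omega'$ runs over all choices of one root of each polynomial. The product lies in $\Z[t,X]$ and has degree $\mathsf d$. Let $P_\nu(X)$ be its lowest non-zero coefficient as a polynomial in $t$.

If $P_\nu(\xi)\ne0$, then $|P_\nu(\xi)|$ is the product of the moduli of the non-zero roots at $X=\xi$. All these roots are $O(|\nu|)$. Hence $\nu\cdot\omega\neq0$ implies
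\[
|\nu\cdot\omega|\ge|P_\nu(\xi)|\,(C|\nu|)^{-\mathsf d}.
\]
A non-zero polynomial $P$ with integer coefficients and degree at most $\mathsf d$ satisfies $\meas\{\xi\in\cK:|P(\xi)|<s\}\le Cs^{1/\mathsf d}$, with $C$ independent of $P$. This follows from the Remez inequality \cite{BrG} on a cube containing $\cK$.

Let $\cK_\delta$ consist of the $\xi\in\cK$ with algebraically independent coordinates such that $|P_\nu(\xi)|\ge\delta^{1/2}|\nu|^{-(D+1)\mathsf d}$ for all $\nu\ne0$. The lemma follows, with $b=(D+2)\mathsf d$ and $a_1=1/(2\mathsf d)$.
\end{proof}

\part{The stability theorem}

\section{The period map}

We need one estimate from the Cauchy theory \cite{Bo}; see also \cite{BGT}. For $n\le3$ there is a Banach space $\mathcal X\subset C([0,2\pi];H^1)$, a Bourgain space, such that
\begin{equation}\label{tri}
\|e^{\ii t\Delta}U\|_{\mathcal X}\le C\|U\|,\qquad
\Big\|\int_0^te^{\ii(t-s)\Delta}(u_1\bar u_2u_3)\,ds\Big\|_{\mathcal X}\le C\prod_{j=1}^3\|u_j\|_{\mathcal X}.
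\end{equation}
By solutions we mean those given by contraction in $\mathcal X$. They conserve mass and energy.

\begin{lemma}\label{period}
Let $B$ be a ball of $H^1$ centered at $0$, and let $\lambda\ge0$ be small. For $U(0)\in 3B$ the solution of \eqref{resc} exists on $[0,2\pi]$, is uniformly Lipschitz in $U(0)$, and satisfies $\|U(t)-e^{\ii t\Delta}U(0)\|\le C\lambda$. The maps
\[
\Phi_\lambda(U(0))=e^{4\pi\ii\kappa\lambda\mathbb L}\,U(2\pi)
\]
are symplectic, preserve $\mathbb L$ and $E_\lambda$, and satisfy $\Phi_0=\mathrm{id}$. On $B$ we have
\[
\partial_\lambda\Phi_\lambda=2\pi X_{Z_\lambda}\circ\Phi_\lambda
\]
for a real Hamiltonian $Z_\lambda$. Its vector field is holomorphic in $(\lambda,U)$, for $U$ in the complexification of $2B$, and there $\|X_{Z_\lambda}-\kappa X_Z\|\le C\lambda$.
\end{lemma}

\begin{proof}
By \eqref{tri}, Picard iteration expresses the solution as a series $\sum_p\lambda^pT_p(U(0),\overline{U(0)})$. Here $T_p$ is a polynomial of degree $2p+1$ with values in $\mathcal X$ and norm at most $C^{p+1}$. This gives the first statement. It also shows that $\Phi_\lambda$ extends holomorphically to small complex $\lambda$ and to the complexification of $3B$.

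At $t=2\pi$ the time integral in $T_1$ keeps only the resonant terms, and the phase factor cancels the contribution of $\mathbb L^2$. Hence
\[
\Phi_\lambda=\mathrm{id}+2\pi\kappa\lambda X_Z+O(\lambda^2).
\]
In particular $X_Z$ is continuous on $H^1$. For small $\lambda$ the inverse of $\Phi_\lambda$ is holomorphic on the complexification of $2B$, and
\[
Y_\lambda:=(2\pi)^{-1}(\partial_\lambda\Phi_\lambda)\circ\Phi_\lambda^{-1}=\kappa X_Z+O(\lambda).
\]

For real $\lambda$, solutions of the linearized equation lie in $C^0H^1\cap C^1H^{-1}$. So their symplectic product can be differentiated in time, and it is constant. The phase factor is the flow of a function of $\mathbb L$. Thus $\Phi_\lambda$ is symplectic and the form $\varpi(Y_\lambda,\cdot)$ is closed. Integrating it along rays of the ball gives $Z_\lambda$.
\end{proof}

Set $h=2\pi\lambda$ and define the continuous curve
\begin{equation}\label{susp}
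W(\tau)=\Phi_{s\lambda}\big(\Phi_\lambda^j(U(0))\big),\qquad \tau=(j+s)h,\quad j=0,1,\dots,\quad 0\le s<1 .
\end{equation}
As long as it stays well inside $B$, it solves Hamilton's equations for $Z(\tau):=Z_{s\lambda}$. This Hamiltonian is $h$-periodic and piecewise continuous in $\tau$. Moreover $W(jh)$ equals $U(2\pi j)$ up to a constant phase.

\section{Averaging}

\subsection{Domains and norms}
Fix $R\ge1$. For $0<\rho\le1$ let $\cD_\rho$ be the complex domain
\[
|\mathrm{Im}\,x|<\rho,\qquad |y|<R+\rho,\qquad \|\zeta\|,\|\bar\zeta\|<R+\rho .
\]
We measure tangent vectors by the largest of the norms of these four components. For a holomorphic Hamiltonian $f$, possibly depending on $\tau$, we set $|f|_\rho=\sup_{\tau}\sup_{\cD_\rho}\|X_f\|$. Let $\cB$ be the set of real points with $|y|+\|\zeta\|^2\le R$.

The flows of the components of $J$ define an action $R_\theta$ of $\T^D$, which translates $x$ and rotates the $\zeta_k$. Let $f_\nu$ be the Fourier coefficients of $\theta\mapsto f\circ R_\theta$. Then
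\[
\{f_\nu,\beta\cdot J\}=\ii(\nu\cdot\beta)f_\nu,\qquad |f_\nu|_\rho\le|f|_\rho .
\]
There are finitely many types, so $R_\theta$ is holomorphic in $\theta$. It maps $\cD_{\rho-\sigma}$ into $\cD_\rho$ when $|\mathrm{Im}\,\theta|_\infty\le\sigma/(2R+2)$. Shifting the contour, we get
\begin{equation}\label{four}
|f_\nu|_{\rho-\sigma}\le2e^{-\sigma|\nu|/(2R+2)}|f|_\rho .
\end{equation}
If $|\chi|_\rho\le\sigma/2$, the flow $\Psi^s$ of $\chi$ maps $\cD_{\rho-2\sigma}$ into $\cD_{\rho-\sigma}$ for $|s|\le1$. Since $X_{f\circ\Psi^s}=(D\Psi^s)^{-1}X_f\circ\Psi^s$, the Cauchy estimates give
\begin{equation}\label{lie}
|f\circ\Psi^s-f|_{\rho-2\sigma}\le C\sigma^{-1}|\chi|_\rho|f|_\rho .
\end{equation}

\subsection{Almost conserved quantities}
Define $a_0$ by $2a_0(4D+2b+1)=1/4$, and put $a=\min(a_0,a_1)$.

\begin{lemma}\label{aver}
Given $R$, $\rho_0\in(0,1]$ and $C_0$, the following holds for all small $\delta$. Let $\xi\in\cK_\delta$ and $0<h\le C_0\delta$. Let $P$ be a real Hamiltonian, $h$-periodic and piecewise continuous in $\tau$, with $|P|_{\rho_0}\le C_0\delta$. Then along any solution of $\kappa\cN+P$ that stays in $\cB$, each of $I_0,\dots,I_m$ varies by at most $1$ for $0\le\tau\le\exp(\delta^{-a})$.
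\end{lemma}

\begin{proof}
The sign plays no role, so take $\kappa=1$. Put
\[
r=\lceil\delta^{-2a_0}\rceil,\qquad\sigma=\rho_0/(4r),\qquad\rho_j=\rho_0-2j\sigma,\qquad\Lambda=(2r^2+1)^D .
\]
By the choice of $a_0$ we have $r\Lambda^2r^{2b}\le C\delta^{-1/4}$. By $h$-periodic symplectic changes of variables we shall bring the Hamiltonian, for $j=0,\dots,r$, to the form $\cN+G_j+F_j$ on $\cD_{\rho_j}$. Here $G_j$ has only resonant harmonics, and
\[
|F_j|_{\rho_j}\le2^{-j}C_0\delta,\qquad |G_j|_{\rho_j}\le2(1-2^{-j})\Lambda C_0\delta .
\]
We start from $G_0=0$ and $F_0=P$.

For the inductive step we drop the index $j$ and write $F=F^{\rm res}+F^{\rm low}+F^{\rm high}$. The three parts collect the resonant harmonics with $|\nu|\le r^2$, the non-resonant ones with $|\nu|\le r^2$, and those with $|\nu|>r^2$. The first two have norm at most $\Lambda|F|_\rho$. By \eqref{four},
\[
|F^{\rm high}|_{\rho-\sigma}\le Cr^De^{-cr}|F|_\rho\le\tfrac14|F|_\rho .
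\]
The equation $\partial_\tau\chi+\{\chi,\cN\}=F^{\rm low}$ has the real, continuous, $h$-periodic solution with harmonics
\[
\chi_\nu(\tau)=\big(1-e^{-\ii h\nu\cdot\omega}\big)^{-1}\int_{\tau-h}^\tau e^{-\ii(\tau-s)\nu\cdot\omega}F_\nu(s)\,ds .
\]
For $|\nu|\le r^2$ we have $h|\nu\cdot\omega|\le\pi$, so $|\chi_\nu|_\rho\le\frac\pi2|F|_\rho/|\nu\cdot\omega|$. Lemma \ref{dio} then gives
\begin{equation}\label{chi}
|\chi|_\rho\le C\Lambda r^{2b}\delta^{-1/2}|F|_\rho\le C2^{-j}\delta^{1/4}\sigma/\Lambda .
\end{equation}

Let $\Psi^s$ be the flow of $\chi$ at frozen $\tau$. The time dependent change of variables $\Psi^1$ replaces a Hamiltonian $H$ by $H\circ\Psi^1-\int_0^1(\partial_\tau\chi)\circ\Psi^s\,ds$. Also $\cN\circ\Psi^1-\cN=-\int_0^1\{\chi,\cN\}\circ\Psi^s\,ds$. So the new Hamiltonian is $\cN+(G+F^{\rm res})+F'$, with
\[
F'=F^{\rm high}+\big((G+F)\circ\Psi^1-(G+F)\big)-\int_0^1\big(F^{\rm low}\circ\Psi^s-F^{\rm low}\big)\,ds .
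\]
By \eqref{lie} and \eqref{chi},
\[
|F'|_{\rho-2\sigma}\le\big(\tfrac14+Cr\Lambda^2r^{2b}\delta^{1/2}\big)|F|_\rho\le\tfrac12|F|_\rho .
\]
This completes the induction.

By \eqref{chi} the successive inverse maps move a point of $\cB$ by $O(\delta^{1/4})$ in total. So in the final variables the solution stays in $\cD_{\rho_0/2}$, and the values of $I_j$ in the two sets of variables differ by $O(\delta^{1/4})$. By Corollary \ref{ints}, $I_j$ commutes with $\cN$ and with $G_r$. Its derivative in the final variables is therefore $\{I_j,F_r\}=O(2^{-r})$. Since $2^{-r}\exp(\delta^{-a})\to0$ as $\delta\to0$, the lemma follows.
\end{proof}

\begin{proposition}\label{conf}
For every $C_1$ there is $R=R(S,\cK,C_1)$ with the following property. In the setting of Lemma \ref{aver}, with $\delta$ small, consider a real solution with $|y(0)|+\|\zeta(0)\|^2\le C_1$. Suppose that, at all the times $jh$ before it leaves $\cB$, the functions $L_2$ and $K_2$ differ from their initial values by at most $1$. Then the solution stays in $\cB$ for $0\le\tau\le\exp(\delta^{-a})$.
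\end{proposition}

\begin{proof}
By Lemma \ref{aver} and \eqref{coer}, at these times $|y|+\|\zeta\|^2\le R_0$, where $R_0$ depends only on $S,\cK,C_1$. Take $R=R_0+1$. The vector field is bounded on $\cB$, so between two such times $|y|+\|\zeta\|^2$ changes by $O(h)<1$.
\end{proof}

\section{Proof of the dynamical results}

The symmetry $U_k(t)\mapsto\overline{U_k(-t)}$ preserves the equation and all our hypotheses. So we may assume $t\ge0$. We fix a ball $B$ whose complexification contains the image of the chart \eqref{chart}, with room to spare.

\subsection{Rescaling}
Let $\Sigma_\vartheta(x,y,\zeta)=(x,\vartheta^2y,\vartheta\zeta)$, with $\bar\zeta$ scaled like $\zeta$. The substitution $\Sigma_\vartheta$ turns a Hamiltonian $f$ into $f^{[\vartheta]}=\vartheta^{-2}f\circ\Sigma_\vartheta$. This operation fixes $\cN$, $L_2$ and $K_2$.

Suppose that $f$ has only terms of weight at least $2$. Then $f^{[\vartheta]}$ and its vector field are holomorphic in $\vartheta$, also at $\vartheta=0$. By the maximum principle, for $|\vartheta|\le1$,
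\begin{equation}\label{max}
\sup_{\cD_\rho}|f^{[\vartheta]}|\le\sup_{\cD_\rho}|f|,\qquad |f^{[\vartheta]}|_\rho\le|f|_\rho .
\end{equation}
If all terms have weight at least $3$, the Schwarz lemma gains a factor $|\vartheta|$.

We apply this to $Z-\cN$ minus its constant term, starting from a fixed small scale at which $\cD_1$ lies in the domain of the chart. We find $|Z^{[\delta]}-\cN|_1\le C\delta$. By Lemma \ref{period} we also have $|(Z(\tau)-\kappa Z)^{[\delta]}|_1\le C\e^2\delta^{-2}$. Since $\e^2\le\delta^3$, in the variables rescaled by $\Sigma_\delta$ the curve \eqref{susp} solves Hamilton's equations for
\begin{equation}\label{scaled}
\kappa\cN+P,\qquad |P|_1\le C_0\delta,\qquad h=2\pi\e^2,
\end{equation}
where $C_0$ depends on $R$.

\subsection{Proof of Theorem \ref{stab}}
In the rescaled variables the hypothesis gives $|y(0)|+\|\zeta(0)\|^2\le C_1$, with $C_1$ depending only on $S$ and $\cK$. Choose $R$ by Proposition \ref{conf}.

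The map $\Phi_\lambda$ preserves $\mathbb L$ and $E_\lambda=\mathbb K+O(\e^2)$. So at the times $jh$ the rescaled $L_2$ is constant, and the rescaled $K_2$ varies by $O(\e^2\delta^{-2})=O(\delta)$. Proposition \ref{conf} applies and gives
\[
d_\xi(U(2\pi j))\le C\delta^2\qquad\text{for}\quad 2\pi j\e^2\le\exp(\delta^{-a}).
\]
The function $d_\xi$ is Lipschitz on $B$ and invariant under the linear flow. By Lemma \ref{period} it changes by $O(\e^2)$ on each interval $[2\pi j,2\pi(j+1)]$. \qed

\subsection{Proof of Theorem \ref{kam}}
We may assume $d>0$. We first center the system \eqref{scaled} at $\cT$.

For $\tau=(j+s)h$ let $\cT_\tau=\Phi_{s\lambda}(\cT)$. These tori are isotropic and are transported by the vector field $X$ of \eqref{scaled}. They depend continuously and $h$-periodically on $\tau$, because $\Phi_\lambda(\cT)=\cT$. Since $\Phi_{s\lambda}=\mathrm{id}+O(\e^2)$, in the rescaled variables they are graphs
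\[
y=f_\tau(x),\qquad\zeta=g_\tau(x),\qquad f_\tau,\,g_\tau=O(\delta)\quad\text{for }|\mathrm{Im}\,x|<\tfrac34\rho_0 .
\]
On the graph we have $\partial_\tau f_\tau=X^y-\partial_xf_\tau\,X^x$ and $\partial_\tau g_\tau=X^\zeta-\partial_xg_\tau\,X^x$. By \eqref{scaled} both are $O(\delta)$ on a slightly smaller strip.

Normalize the symplectic form as $\sum dx_j\wedge dy_j+\varpi_0$, with $\varpi_0$ its $\zeta$-part. Define
\[
\Theta_\tau(x,y,\zeta)=\Big(x,\ \big(y_j+f_{\tau,j}(x)-\varpi_0(\partial_{x_j}g_\tau(x),\zeta)\big)_j,\ \zeta+g_\tau(x)\Big).
\]
In the pull-back of the symplectic form the terms $dx\wedge d\zeta$ cancel, and the terms $dx\wedge dx$ vanish because $\cT_\tau$ is isotropic. So $\Theta_\tau$ is symplectic. On $\cD_{\rho_0/2}$ we have $\Theta_\tau=\mathrm{id}+O(\delta)$ and $\partial_\tau\Theta_\tau=O(\delta)$.

In the new variables the vector field is therefore $\kappa X_{\cN}+O(\delta)$ on $\cD_{\rho_0/4}$. It is symplectic and tangent to the torus $\{y=0,\ \zeta=0\}$. The associated closed $1$-form vanishes along this torus, so it is exact. The new Hamiltonian is thus $\kappa\cN+P'$, with $|P'|_{\rho_0/4}\le C\delta$. By tangency, and after dropping a function of $\tau$, $P'$ has only terms of weight at least $2$.

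At the times $jh$ the rescaled mass and energy, composed with $\Theta_0$, take the form
\[
\text{const}+L_2+L',\qquad\text{const}+K_2+K',\qquad L',K'=O(\delta)\ \text{ on }\cD_{\rho_0/4}.
\]
The flows of $\mathbb L$ and $E_\lambda$ are tangent to $\cT$. So at points of $\cT$ their differentials vanish on the symplectic orthogonal of the tangent space, which contains the $x$ and $\zeta$ directions. Hence, with the right constants, $L'$ and $K'$ also have only terms of weight at least $2$.

Now rescale once more by $\Sigma_\vartheta$, with $\vartheta=\sqrt d/\delta\le1$. By \eqref{max} the bounds on $P'$, $L'$ and $K'$ persist. The initial point satisfies $|y|+\|\zeta\|^2\le C_1$, with $C_1$ independent of $d$, $\delta$ and $R$. Proposition \ref{conf}, with $\rho_0/4$ in place of $\rho_0$, gives
\[
\dist_{H^1}(U(2\pi j),\cT)\le C\delta\vartheta=C\sqrt d\qquad\text{for}\quad 2\pi j\e^2\le\exp(\delta^{-a}).
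\]
For intermediate times we use that the flow is Lipschitz and preserves $\cT$. \qed

\subsection{Proof of Theorem \ref{inst}}
We use the variables $(x,y,z)$ of \eqref{chart}. Let $\mathcal Az$ be the $z$-component of $\kappa X_{\cN}$. If $|y|\le\varrho^2$ and $\|z\|\le\varrho$ with $\varrho$ small, the curve \eqref{susp} satisfies
\[
\dot z=\mathcal Az+O(\varrho^2+\e^2),\qquad\dot y=O(\varrho^3+\e^2).
\]
The black blocks of $\mathcal A$ generate bounded groups. On a red edge, $\ii\kappa\mathcal A$ acts on $(z_k,\bar z_{k'})$ with eigenvalues $\frac12(\xi_i-\xi_j\pm\sqrt{\Delta_{ij}})$, and every pair $\{i,j\}$ occurs. Let $\gamma>0$ be the largest of the numbers $\frac12\sqrt{-\Delta_{ij}}$ with $\Delta_{ij}<0$. Then $\|e^{\tau\mathcal A}\|\le Ce^{\gamma\tau}$ for $\tau\ge0$, and there is a unit vector $z_0$ with $\|e^{\tau\mathcal A}z_0\|=e^{\gamma\tau}$.

Start from $y=0$ and $z=c_1\delta z_0$, where the constant $c_1$ is so small that $d_\xi\le\delta^2$. Put $\varrho(\tau)=c_1\delta e^{\gamma\tau}$, so that $\e^2\le C\varrho^3$. As long as $\|z\|\le2\varrho$ and $|y|\le\varrho^2$, Duhamel's formula gives
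\[
\|z-c_1\delta e^{\tau\mathcal A}z_0\|\le C\varrho^2,\qquad|y|\le C\varrho^3 .
\]
So these bounds persist until $\varrho$ reaches a fixed small constant $c_2$. This happens at a time $\tau=O(\log(1/\delta))$. At the preceding multiple of $h$ we have $\|z\|\ge c_2/4$, which proves the theorem. \qed

\end{document}
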